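\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title{Shadows, trees and the cylindrical capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The displacement energy of a star-shaped domain in $\C^{n}$ is at most its cylindrical capacity. We show that this inequality cannot be reversed, even up to a constant: for every $n\geq 2$ there are smooth star-shaped domains with displacement energy at most $1$ and arbitrarily large cylindrical capacity. The products of these domains with $\C$ have cylindrical capacity at most $1$, so this capacity is not stable and does not have the product property.
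\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

There are many ways to assign a symplectic size to a domain $X\subset\C^{n}$, and a basic problem of quantitative symplectic topology is to decide which of them carry the same information; see the survey \cite{CHLS}. Four classical ones are the Gromov width, the Hofer--Zehnder capacity, Hofer's displacement energy and the cylindrical capacity. On star-shaped domains they satisfy
\begin{equation}\label{eq:chain}
c_{Gr}(X)\leq c_{HZ}(X)\leq e(X)\leq c^{Z}(X)~,
\end{equation}
see \cite{Gr,Ho,HZ}. Hermann \cite{He} separated the bottom of this chain from the top by constructing star-shaped domains of small volume, hence of small Gromov width, and large cylindrical capacity.

This leaves the question of whether the cylindrical capacity is controlled by the capacities that come from Hamiltonian dynamics. Concretely: {\em if a domain can be displaced with little energy, does it embed in a thin cylinder?} The answer is positive in several cases. On convex domains all normalized capacities agree up to a factor depending on $n$ \cite{Vi}, although they need not be equal \cite{HKO}. On centrally symmetric convex domains the last three terms of (\ref{eq:chain}) agree up to a universal factor, by Gluskin and Ostrover \cite{GO}. These three terms are equal on convex domains in $\C^{2}$, by Edtmair \cite{Ed} and Abbondandolo, Edtmair and Kang \cite{AEK}. All four are equal on monotone toric domains \cite{GHR,CGH}. To our knowledge, no star-shaped domain with $e(X)<c^{Z}(X)$ was known.

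In this paper we answer the question in the negative in every dimension $2n\geq 4$: the ratio $c^{Z}/e$ is unbounded on star-shaped domains. The same examples settle, for the cylindrical capacity, the question of the behaviour of capacities under products, which is also discussed in \cite{CHLS}.

\subsection{Shadows and cylinders}\label{subsec:shadow}
Write the points of $\C^{n}=\C\times\C^{n-1}$ as $(z,w)$ with $z=x+iy$, and let $\pr(z,w)=z$. Put $Z(A)=\{\pi|z|^{2}<A\}$. By a {\em star-shaped domain} we mean a set
$$X=\{t\theta\ |\ \theta\in S^{2n-1},\ 0\leq t<r(\theta)\}$$
where $r:S^{2n-1}\to(0,\infty)$ is smooth.

\begin{dfn}
The {\em cylindrical capacity} of an open set $U\subset\C^{n}$ is
$$c^{Z}(U)=\inf\{A\ |\ U \text{ embeds symplectically in } Z(A)\}~.$$
The {\em displacement energy} $e(K)$ of a bounded set $K\subset \C^{n}$ is the infimum of $\int_{0}^{1}(\max H_{t}-\min H_{t})\,dt$ over the compactly supported Hamiltonians $H$ whose time-one map takes $\overline{K}$ to a set disjoint from $\overline{K}$.
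\end{dfn}

Cornea and Shelukhin \cite{CS} measure a Lagrangian cobordism in $\C\times M$ by its {\em shadow}, the area of its projection to $\C$ with the bounded holes filled in. The same measurement applies to compact subsets of $\C^{n}$. For a star-shaped domain, $c^{Z}(X)$ is the infimum of the shadows of the Hamiltonian images of $\overline{X}$, by the extension after restriction principle \cite{EH}.

Our approach is modelled on the two halves of the main estimate of \cite[\S 3]{CS}, which descend from arguments of Hofer and of Gromov. First, a shadow is swept away by a Hamiltonian $h(x)$ whose derivative exceeds the height of the shadow, at a cost equal to its area. Second, a small shadow forces a holomorphic curve of small area through a prescribed point, and Lelong's inequality then gives a lower bound. We apply the first mechanism to each component of each slice $\{w=\mathrm{const}\}$, so that only the largest component is paid for. We apply the second to a path of curves, one of which is forced to cover many components at once. The gap between the two estimates gives the theorem.

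\subsection{Statement of the main result}

\begin{thm}\label{thm:main}
Let $n\geq 2$. For every $N>0$ there is a star-shaped domain $X\subset\C^{n}$ with the following properties.
\begin{itemize}
\item[i.] $e(X)\leq 1$.
\item[ii.] $c^{Z}(X)\geq N$.
\item[iii.] $c^{Z}(X\times\C)\leq 1$, and therefore $c^{Z}(X\times X)\leq 1$.
\end{itemize}
Moreover:
\begin{itemize}
\item[iv.] There is an unbounded open set $U\subset\C^{n}$ that embeds symplectically in no cylinder $Z(A)$, although $c^{Z}(U\times\C)\leq 1$ and $e(K)\leq 1$ for every compact $K\subset U$.
\end{itemize}
\end{thm}

A capacity $c$ is called {\em stable} if $c(X\times\C)=c(X)$, and it has the {\em product property} if $c(X\times X')=\min\{c(X),c(X')\}$. By points ii and iii, both properties fail for $c^{Z}$ by an arbitrarily large factor.

Section \ref{sec:back} collects three elementary tools. In \S\ref{sec:tech} we prove a non-squeezing result for a compact set shaped like a binary tree, which is the only place where holomorphic curves are used. Theorem \ref{thm:main} is deduced in \S\ref{sec:proof}, and \S\ref{sec:comm} discusses its scope.

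\section{Background: shears, suspension and area}\label{sec:back}

We denote by $\omega$ the standard symplectic form, which is $dx\wedge dy$ on the first factor. The Hamiltonian vector field of $H$ is defined by $\omega(X^{H},\cdot)=-dH$, so that $\dot{x}=-\partial_{y}H$ and $\dot{y}=\partial_{x}H$. Its flow is $\phi^{H}_{t}$. If $H$ depends on $w$ only through $|w|$, then this flow preserves $|w|$.

\subsection{Shears}
We call a smooth function $H:\C^{n}\to\R$ a {\em shear} if it depends only on $x$ and $|w|$. To a shear we associate the open set
$$W_{H}=\{2|y|<\partial_{x}H\}\subset\C^{n}~.$$

\begin{lem}\label{lem:shear}
The flow of a shear $H$ is complete, and $\phi^{H}_{t}(W_{H})\cap W_{H}=\emptyset$ for $|t|\geq 1$. If $0\leq H\leq a$, then $e(K)\leq a$ for every compact $K\subset W_{H}$.
\end{lem}

\begin{proof}
The flow preserves $x$ and $|w|$, hence $\partial_{x}H$, and it changes $y$ to $y+t\,\partial_{x}H$. So it is complete. If $p$ and $\phi^{H}_{t}(p)$ both lie in $W_{H}$, their $y$-coordinates differ by less than $\partial_{x}H(p)$, and so $|t|<1$. For the last claim, multiply $H$ by a compactly supported function with values in $[0,1]$ that equals $1$ near $\bigcup_{t\in[0,1]}\phi_{t}^{H}(K)$.
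\end{proof}

\subsection{Suspension}
Let $H:\C^{n}\to\R$ have a complete flow, and give $\R^{2}$ the form $dt\wedge dh$. The map used to build Lagrangian suspensions (see \cite[\S 2.5]{CS}),
\begin{equation}\label{eq:susp}
\Phi(t,h,p)=\bigl(t,\ h+H(p),\ \phi^{H}_{t}(p)\bigr)~,
\end{equation}
is a symplectomorphism of $\R^{2}\times\C^{n}$. Indeed, it pulls $dt\wedge dh$ back to $dt\wedge dh+dt\wedge dH$, and it pulls $\omega$ back to $\omega-dt\wedge dH$.

\subsection{Lelong's inequality}\label{subsec:lelong}
Let $v$ be a proper holomorphic map from a Riemann surface without boundary to an open ball of radius $r$ in $\C^{k}$. If $v$ sends some point to the center of the ball and is not constant near that point, then $\int v^{\ast}\omega\geq\pi r^{2}$; see \cite{GH}.

\section{The main technical result}\label{sec:tech}

Fix $n\geq 2$ and an integer $m\geq 1$. The vertices of the binary tree of depth $m$ are the words $\tau$ in the letters $0,1$ of length $|\tau|\leq m$. The words of length $m$ are the {\em leaves}. We write $\tau|k$ for the initial segment of $\tau$ of length $k$.

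Let $I_{\emptyset}=(-\frac12,\frac12)$, and let $I_{\tau 0}$ and $I_{\tau 1}$ be the leftmost and the rightmost open quarter of $I_{\tau}$. For $|\tau|=j$ the interval $I_{\tau}$ has length $4^{-j}$, so the open rectangle
$$Q_{\tau}=I_{\tau}\times\bigl(-\tfrac12\, 4^{j},\tfrac12\, 4^{j}\bigr)\subset\C$$
has area $1$. Let $\widehat{I}_{\tau}$ and $\widehat{Q}_{\tau}$ be the closed interval and the closed rectangle with the same centers as $I_{\tau}$ and $Q_{\tau}$ and with sides twice as long. If $I_{\tau}$ is translated to $(-2\ell,2\ell)$, then $\widehat{I}_{\tau0}$ and $\widehat{I}_{\tau1}$ become $\mp[\frac{\ell}{2},\frac{5\ell}{2}]$. This gives:
\begin{itemize}
\item[(T1)] If $\tau$ is an initial segment of $\tau'$, then $I_{\tau'}\subset I_{\tau}$ and $\widehat{I}_{\tau'}\subset\widehat{I}_{\tau}$.
\item[(T2)] If neither of $\tau,\tau'$ is an initial segment of the other, then $\widehat{I}_{\tau}\cap\widehat{I}_{\tau'}=\emptyset$. In particular $Q_{\tau}\cap Q_{\tau'}=\emptyset$.
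\end{itemize}

The levels of the tree will lie over concentric shells in $\C^{n-1}$. Put
\begin{equation}\label{eq:const}
\delta=\tfrac12\,4^{-m}~,\qquad L=4^{m+2}(m+1)~,\qquad \rho(w)=|w|/L~.
\end{equation}
Let $S_{0}=[0,2]$ and $S_{j}=[2^{j},2^{j+1}]$ for $1\leq j\leq m$. Let $\widehat{S}_{j}$ be the set of points of $[0,\infty)$ at distance at most $1$ from $S_{j}$. We consider the compact set
$$P_{m}=\bigcup_{|\tau|\leq m}\bigl\{(z,w)\ \big|\ z\in\widehat{Q}_{\tau},\ \rho(w)\in\widehat{S}_{|\tau|}\bigr\}\subset\C^{n}~.$$

\begin{prop}\label{prop:tree}
If an open neighbourhood of $P_{m}$ embeds symplectically in $Z(A)$, then $A\geq m+1$.
\end{prop}

\begin{rem}
a. Each connected component of each slice $P_{m}\cap\{w=\mathrm{const}\}$ has area bounded independently of $m$. The lower bound comes from the way these components branch as $|w|$ grows.

b. The counting step of the proof is the argument by which Paterson and Hewitt \cite{PH} showed that the number of pebbles needed to pebble a binary tree grows with its depth. One looks at the moment when the last path between the root and a leaf becomes blocked. Here the pebbles are the pieces of a holomorphic curve.
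\end{rem}

For the rest of this section we write $P=P_{m}$, and we assume by contradiction that $\iota$ is a symplectic embedding of a neighbourhood of $P$ in $Z(A)$ with $A<m+1$.

\subsection{Outline of the proof}
For a leaf $\sigma$ let $z_{\sigma}\in\R\subset\C$ be the midpoint of $I_{\sigma}$. By (T1), $z_{\sigma}\in Q_{\sigma|k}$ for all $0\leq k\leq m$. Hence $P$ contains the {\em sheet}
$$\Sigma_{\sigma}=\{z_{\sigma}\}\times\{\rho\leq 2^{m+1}\}~,$$
a closed ball in a complex hyperplane. Its boundary lies at the last level of the tree.

The embedding $\iota$ provides a path of holomorphic spheres of area $A$ that starts at the origin and ends away from $P$ (\S\ref{subsec:path}). Because $L$ is large, a sphere that passes over a rectangle $Q_{\tau}$ at the level $|\tau|$ covers the whole rectangle (\S\ref{subsec:cover}). Thus the first sphere meets all the sheets. Intersections with a sheet can be lost only through its boundary, so the last sphere that meets all the sheets meets one of them, $\Sigma_{\sigma}$, only along its boundary (\S\ref{subsec:last}). This sphere must meet the other sheets after they have branched off from $\sigma$. There are $m$ such branchings, and each contributes a rectangle to the projection of the sphere (\S\ref{subsec:count}).

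\subsection{A path of holomorphic spheres}\label{subsec:path}
The next lemma comes from the proof of Gromov's non-squeezing theorem \cite{Gr}.

\begin{lem}\label{lem:path}
There are an open neighbourhood $O$ of $P$, a closed symplectic manifold $(M,\omega)$ containing $O$ as an open symplectic submanifold, a compatible almost complex structure $J$ on $M$ with $J=i$ on $O$, and a continuous path $u_{s}:S^{2}\to M$, $s\in[0,1]$, of $J$-holomorphic spheres of area $A$, such that
$$(0,0)\in u_{0}(S^{2})\qquad\text{and}\qquad u_{1}(S^{2})\cap P=\emptyset~.$$
\end{lem}

\begin{proof}
Choose $O$ relatively compact in the domain of $\iota$. The projection of $\iota(\overline{O})$ to $\C^{n-1}$ lies in an open ball $B$. Take a second open ball $B'$, of radius $r$ with $\pi r^{2}>A$, and a flat torus $T=\C^{n-1}/\Lambda$ in which the closures of $B$ and $B'$ embed disjointly. Let $M=S^{2}\times T$, where $S^{2}$ has area $A$. The open disc of area $A$ embeds in $S^{2}$, so $\iota$ identifies a neighbourhood of $\overline{O}$ with a subset of $S^{2}\times B$. Let $J_{0}$ be a compatible almost complex structure that equals $i$ near $\overline{O}$ and is the product structure on $S^{2}\times B'$.

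The class $\alpha=[S^{2}\times pt]$ generates $\pi_{2}(M)$. So holomorphic spheres in this class are simple, and they cannot bubble. Up to reparametrization they form a compact set, also when the almost complex structure varies in a compact family.

Let $b$ be the center of $B'$, and fix $q\in S^{2}\times\{b\}$. Let $u$ be a $J_{0}$-holomorphic sphere in the class $\alpha$ with $u(\zeta)=q$. The $T$-component of $u$ is a proper holomorphic map from $u^{-1}(S^{2}\times B')$ to $B'$, of area at most $A<\pi r^{2}$. By \S\ref{subsec:lelong} it is constant on the connected component of $\zeta$. This component is then open and closed in $S^{2}$, so $u(S^{2})\subset S^{2}\times\{b\}$ and $u$ misses $P$. By compactness, if $J$ is sufficiently $C^{\infty}$-close to $J_{0}$, then all $J$-holomorphic spheres in the class $\alpha$ through $q$ miss $P$.

No sphere in the class $\alpha$ is contained in $\overline{O}$, since $\omega$ is exact near $\overline{O}$. We may therefore choose such a $J$ to be regular for the class $\alpha$ and equal to $J_{0}$ on $\overline{O}$; see \cite[\S\S 3.1--3.2]{MS}. The moduli space of $J$-holomorphic spheres in the class $\alpha$ with one marked point is then a closed manifold of dimension $2n$. Its evaluation map to $M$ has degree $1$ modulo $2$, because it is cobordant to the evaluation map of the product structure, which is a diffeomorphism; see \cite[\S 9.3]{MS}.

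Some connected component of the moduli space thus has odd degree and maps onto $M$. In this component, join a preimage of $(0,0)\in P$ to a preimage of $q$ by a path. A lift of this path to parametrized spheres has the required properties.
\end{proof}

By unique continuation, none of the $u_{s}$ is constant on a non-empty open set. So \S\ref{subsec:lelong} applies to $u_{s}$ in each Euclidean ball that is contained in $O$ and centered at a point of $u_{s}(S^{2})$.

\subsection{Covering a rectangle}\label{subsec:cover}

\begin{lem}\label{lem:cover}
Let $u$ be one of the spheres $u_{s}$. Suppose that $u(\zeta)=(z_{0},w_{0})\in P$ with $z_{0}\in Q_{\tau}$ and $\rho(w_{0})\in S_{|\tau|}$. Then:
\begin{itemize}
\item[a.] the holomorphic function $\pr\circ\, u$ is not constant near $\zeta$;
\item[b.] for each $z\in Q_{\tau}$, the image of $u$ contains a point $(z,w)\in P$ with $|w-w_{0}|\leq L/4$.
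\end{itemize}
\end{lem}

\begin{proof}
Let $D=Q_{\tau}\times\{|w-w_{0}|<L/2\}$. By (\ref{eq:const}), the ball of radius $\delta$ around any point of $D$ lies in $\widehat{Q}_{\tau}\times\{\rho\in\widehat{S}_{|\tau|}\}\subset P$. Let $\Gamma$ be the connected component of $u^{-1}(D)$ that contains $\zeta$.

We claim that $|w-w_{0}|\leq L/4$ on $u(\Gamma)$. Otherwise, as $u(\Gamma)$ is connected, it contains a point with $|w-w_{0}|=2\delta k$ for each integer $0\leq k\leq L/(8\delta)$. The open balls of radius $\delta$ around these points are disjoint, and there are more than $L/(8\delta)$ of them. Lelong's inequality gives
$$A\geq\frac{L}{8\delta}\,\pi\delta^{2}=\pi(m+1)~,$$
which contradicts $A<m+1$.

It follows that $f=\pr\circ\,u:\Gamma\to Q_{\tau}$ is proper. Indeed, for a compact set $F\subset Q_{\tau}$ we have
$$f^{-1}(F)=\Gamma\cap u^{-1}\bigl(F\times\{|w-w_{0}|\leq L/4\}\bigr)~.$$
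The second set on the right is a compact subset of $u^{-1}(D)$, and $\Gamma$ is closed in $u^{-1}(D)$.

If $f$ were constant, then $\Gamma$ would be compact and open, hence equal to $S^{2}$. This is impossible, since $D\subset\C^{n}$ contains no non-constant holomorphic sphere. As $\Gamma$ is connected, this proves a. The image of $f$ is now both open and closed in $Q_{\tau}$, which proves b.
\end{proof}

\subsection{The last sphere that meets every sheet}\label{subsec:last}
Let $\mathcal{T}$ be the set of those $s\in[0,1]$ for which $u_{s}(S^{2})$ meets $\Sigma_{\sigma}$ for every leaf $\sigma$. This set is closed, since the sheets are compact, and $1\notin\mathcal{T}$. Lemma \ref{lem:cover}.b, applied at $(0,0)$ with $\tau=\emptyset$, shows that $0\in\mathcal{T}$.

Let $s_{\ast}=\max\mathcal{T}<1$ and $u=u_{s_{\ast}}$. As there are finitely many leaves, we can find a leaf $\sigma$ and a sequence $s_{k}\searrow s_{\ast}$ such that each $u_{s_{k}}$ misses $\Sigma_{\sigma}$. We claim that
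\begin{equation}\label{eq:boundary}
u(S^{2})\cap\Sigma_{\sigma}\subset\{\rho=2^{m+1}\}~.
\end{equation}

Suppose instead that $u(\zeta)=(z_{\sigma},w_{0})$ with $\rho(w_{0})<2^{m+1}$. Choose $j$ with $\rho(w_{0})\in S_{j}$. By Lemma \ref{lem:cover}.a with $\tau=\sigma|j$, the point $\zeta$ is an isolated zero of $\pr\circ\,u-z_{\sigma}$. Take a closed disc around $\zeta$ that $u$ maps into the open set $O\cap\{\rho<2^{m+1}\}$. For large $k$ the same holds for $u_{s_{k}}$, and the holomorphic functions $\pr\circ\,u_{s_{k}}-z_{\sigma}$ converge uniformly on this disc to $\pr\circ\,u-z_{\sigma}$. By Hurwitz's theorem they have a zero in the disc for large $k$. Then $u_{s_{k}}$ meets $\Sigma_{\sigma}$, a contradiction. This proves (\ref{eq:boundary}).

\subsection{The projection of this sphere}\label{subsec:count}
Let $\Pi=\pr\bigl(u(S^{2})\cap O\bigr)\subset\C$. We will find $m+1$ disjoint rectangles in $\Pi$.

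Since $s_{\ast}\in\mathcal{T}$, the sphere $u$ meets $\Sigma_{\sigma}$. By (\ref{eq:boundary}) it does so at a point with $\rho\in S_{m}$. Lemma \ref{lem:cover}.b gives $Q_{\sigma}\subset\Pi$.

For $1\leq j\leq m$, let $\sigma_{j}$ be the leaf obtained from $\sigma$ by changing its $j$-th letter. The sphere $u$ meets $\Sigma_{\sigma_{j}}$ at some point $(z_{\sigma_{j}},w_{j})$. Choose $k$ with $\rho(w_{j})\in S_{k}$ and put $\tau_{j}=\sigma_{j}|k$. Lemma \ref{lem:cover}.b gives $Q_{\tau_{j}}\subset\Pi$.

We claim that $k\geq j$. If $k<j$, then $\tau_{j}=\sigma|k$, and so $z_{\sigma}\in Q_{\tau_{j}}$. By Lemma \ref{lem:cover}.b, the image of $u$ then contains a point $(z_{\sigma},w)$ with
$$\rho(w)\leq 2^{k+1}+\tfrac14\leq 2^{m}+\tfrac14<2^{m+1}~.$$
This contradicts (\ref{eq:boundary}).

So $\tau_{j}$ agrees with $\sigma$ in its first $j-1$ letters and differs from $\sigma$ in the $j$-th. None of the words $\tau_{1},\ldots,\tau_{m},\sigma$ is therefore an initial segment of another. By (T2), the $m+1$ corresponding rectangles are disjoint, and each has area $1$. The form $u^{\ast}\omega$ is non-negative on $S^{2}$, and on $u^{-1}(O)$ it dominates $(\pr\circ\,u)^{\ast}(dx\wedge dy)$. Hence
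$$A=\int_{S^{2}}u^{\ast}\omega\ \geq\ \int_{u^{-1}(O)}(\pr\circ\,u)^{\ast}(dx\wedge dy)\ \geq\ \Area(\Pi)\ \geq\ m+1~.$$
This contradicts our assumption and proves Proposition \ref{prop:tree}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first move $P_{m}$ into a compact set $Y$ that is star-shaped with respect to the origin. We then find a shear, bounded independently of $m$, that displaces $Y$. The four points of the theorem follow in order. We keep the notation of \S\ref{sec:tech}.

\subsection{A union of cones}
For $0\leq j\leq m$ let $E_{j}=\bigcup_{|\tau|=j}\widehat{I}_{\tau}$. By (T1) and (T2), this is a disjoint union of closed intervals of length $2\cdot4^{-j}$, and $[-1,1]=E_{0}\supset E_{1}\supset\dots\supset E_{m}$. Define
\begin{align*}
Y_{0}&=\{\rho\leq 3,\ |x|\leq 3,\ |y|\leq 3\}~,\\
Y_{j}&=\{\rho\leq 3\cdot 2^{j},\ x\in\rho E_{j},\ |y|\leq 4\rho\}~,\qquad 1\leq j\leq m~,
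\end{align*}
and $Y=Y_{0}\cup\dots\cup Y_{m}$. The function $\rho$ is homogeneous of degree one, so the compact set $Y$ satisfies $tY\subset Y$ for $t\in[0,1]$.

Choose a smooth function $\kappa:[0,\infty)\to\R$ that is constant near $0$, takes values in $[\frac12,1]$ on $[0,1]$, and satisfies $\kappa(\rho)=\rho$ for $\rho\geq1$. The flow of the smooth Hamiltonian $-xy\log\kappa(\rho)$ preserves $\rho$ and is linear in $(x,y)$, so it is complete. Its time-one map $\Psi$ is a symplectomorphism of $\C^{n}$ that preserves $\rho$ and changes $(x,y)$ to $(\kappa(\rho)x,\ y/\kappa(\rho))$. We claim that
\begin{equation}\label{eq:incl}
\Psi(P_{m})\subset Y~.
\end{equation}

On the piece of $P_{m}$ indexed by the empty word we have $|x|,|y|\leq1$ and $\rho\leq3$. There $\frac12\leq\kappa\leq3$, so this piece is mapped into $Y_{0}$. On a piece indexed by a word of length $j\geq1$ we have $x\in E_{j}$, $|y|\leq4^{j}$ and $1\leq 2^{j-1}\leq\rho\leq3\cdot2^{j}$. Its image satisfies $x\in\rho E_{j}$ and $|y|\leq4^{j}/\rho\leq4\rho$, so it lies in $Y_{j}$. This proves (\ref{eq:incl}).

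\subsection{The domain and its displacement energy}\label{subsec:domain}

\begin{lem}\label{lem:H}
There is a shear $H$ with $0\leq H\leq 432$ and $Y\subset W_{H}$, which vanishes when $|x|$ is large.
\end{lem}

\begin{proof}
For $0\leq j\leq m$, choose a smooth compactly supported function $g_{j}:\R\to[0,3\cdot4^{-j}]$ with $g_{j}'=1$ on $E_{j}$. Such a function rises along each interval of $E_{j}$ and falls back in the gaps. Put $V_{0}=[0,4)$ and $V_{j}=(3\cdot2^{j-1},2^{j+2})$ for $1\leq j\leq m$. For $\rho\in V_{j}$ define $H_{j}$ by
$$H_{0}=144\,g_{0}(x/4)~,\qquad H_{j}=9\rho^{2}g_{j}(x/\rho)\quad(j\geq1)~.$$
In both cases $0\leq H_{j}\leq432$.

We check that $\partial_{x}H_{j}>2|y|$ at each point of $Y$ with $\rho\in V_{j}$. If $j=0$, such a point has $|x|\leq4$ and $|y|\leq16$, while $\partial_{x}H_{0}=36$. If $j\geq1$, then $\rho>3\cdot2^{j-1}$, so the point lies in some $Y_{k}$ with $k\geq j$. Hence $x/\rho\in E_{k}\subset E_{j}$ and $\partial_{x}H_{j}=9\rho>2|y|$.

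The sets $V_{j}$ cover $[0,3\cdot2^{m}]$. Choose smooth functions $\chi_{j}\geq0$ on $[0,\infty)$, with compact support in $V_{j}$, such that $\sum_{j}\chi_{j}\leq1$ with equality on $[0,3\cdot2^{m}]$. Put $H=\sum_{j}\chi_{j}(\rho)H_{j}$. This function is smooth, since it equals $H_{0}$ for $\rho\leq3$. The $\chi_{j}$ do not depend on $x$, so $\partial_{x}H=\sum_{j}\chi_{j}(\rho)\,\partial_{x}H_{j}>2|y|$ on $Y$.
\end{proof}

For $\theta\in S^{2n-1}$ let
$$r_{-}(\theta)=\max\{t\geq 0\ |\ t\theta\in Y\}~,\qquad r_{+}(\theta)=\sup\{t\geq 0\ |\ [0,t]\,\theta\subset W_{H}\}~.$$
The function $r_{-}$ is upper semicontinuous and $r_{+}$ is lower semicontinuous. We have $r_{-}<r_{+}$, because $[0,r_{-}(\theta)]\,\theta\subset Y\subset W_{H}$. A partition of unity gives a smooth function $r$ with $r_{-}<r<r_{+}$. The star-shaped domain $X'$ defined by $r$ satisfies
$$Y\subset X'\qquad\text{and}\qquad\overline{X'}\subset W_{H}~.$$

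Now rescale. Let $\lambda=432^{-1/2}$ and put
$$X_{m}=\lambda X'~,\qquad G_{m}(p)=\lambda^{2}H(p/\lambda)~.$$
Then $G_{m}$ is a shear with $0\leq G_{m}\leq1$, and $\overline{X_{m}}\subset\lambda W_{H}=W_{G_{m}}$. Lemma \ref{lem:shear} gives $e(X_{m})\leq1$ for every $m$. This is point i.

\subsection{The cylindrical capacity}
By (\ref{eq:incl}), the set $\Psi^{-1}(X')$ is an open neighbourhood of $P_{m}$. Proposition \ref{prop:tree} gives $c^{Z}(X')\geq m+1$, that is,
\begin{equation}\label{eq:lower}
c^{Z}(X_{m})\geq\frac{m+1}{432}~.
\end{equation}
Point ii holds for $X=X_{m}$ as soon as $m+1\geq432N$.

\subsection{The product with a plane}
Point iii follows from the next lemma, applied to $G_{m}$, and from the inclusion $X\times X\subset (X\times\C)\times\C^{n-1}$. The proof winds the suspension around an annulus. This is a form of the wrapping construction of Lalonde and McDuff \cite{LM}.

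\begin{lem}\label{lem:wrap}
If $G$ is a shear with $0\leq G\leq1$, then $c^{Z}(W_{G}\times\C)\leq1$.
\end{lem}

\begin{proof}
Let $\epsilon>0$, and let $f:\R\to(0,\epsilon)$ be an increasing diffeomorphism. The map $(x,y)\mapsto(x/f'(y),f(y))$ identifies $\C$ symplectically with the strip $\R\times(0,\epsilon)$. Restrict the suspension map (\ref{eq:susp}) of $G$ to this strip and reduce $t$ modulo $1$. We obtain a symplectic immersion
$$\R\times(0,\epsilon)\times W_{G}\ \longrightarrow\ (\R/\Z)\times(0,1+\epsilon)\times\C^{n}~.$$

Suppose that $(t,h,p)$ and $(t',h',p')$ have the same image. Then $k=t-t'$ is an integer and $\phi_{k}^{G}(p)=p'$. Lemma \ref{lem:shear} forces $k=0$, and then $p=p'$ and $h=h'$. So the immersion is injective, and being of codimension zero it is an embedding. Finally, the map $(t,h)\mapsto\sqrt{h/\pi}\,e^{-2\pi it}$ embeds $(\R/\Z)\times(0,1+\epsilon)$ symplectically in the disc of area $1+\epsilon$.
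\end{proof}

\subsection{An open set that fits in no cylinder}
Each $G_{m}$ vanishes for large $|x|$. Translate the pairs $(X_{m},G_{m})$ in the $x$-direction so that the supports of the $G_{m}$ lie over a locally finite family of disjoint intervals of the $x$-axis. Let $U$ be the union of the translated domains and $G$ the sum of the translated functions. Then $G$ is a shear, $0\leq G\leq1$ and $U\subset W_{G}$. By (\ref{eq:lower}), $U$ embeds in no cylinder. The other two claims of point iv follow from Lemmas \ref{lem:shear} and \ref{lem:wrap}. Theorem \ref{thm:main} is proved. \qed

\section{Additional comments}\label{sec:comm}

\subsection{Stable capacities}
Let $c$ be a normalized capacity, defined in dimensions $2n$ and $2n+2$, which is monotone under all symplectic embeddings and stable. Point iii gives $c(X_{m})\leq1$. So no such capacity can bound $c^{Z}$ from above, up to a constant, on star-shaped domains.

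Guth \cite{Gu} showed that an additional factor can make embeddings much more flexible. In his examples the extra factor overcomes a volume obstruction. Here the target already has infinite volume, and the obstruction that disappears comes from holomorphic spheres. The step that breaks down is in \S\ref{subsec:last}. The product of a sheet with a large disc has boundary at every level of the tree, so intersections can be lost near the root.

\subsection{Small slices}
Schlenk \cite{Sch} showed that a ball can be embedded symplectically so that all its slices $\{w=\mathrm{const}\}$ have small area. Small slices therefore do not by themselves imply small displacement energy. Lemma \ref{lem:shear} uses the rotational symmetry in $w$, which keeps each trajectory among slices of the same shape.

\subsection{Convex domains}
Our construction needs slices with many components, whereas the slices of a convex domain are connected. It does not decide whether the equality $c_{HZ}=c^{Z}$ of \cite{Ed,AEK} extends to convex domains in $\C^{n}$ for $n\geq3$.

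\end{document}
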